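\documentclass[reqno]{amsart}
\usepackage[a4paper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Coloc}{Coloc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\rank}{rank}
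\DeclareMathOperator*{\colim}{colim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\mm}{/\!\!/}

\title{Chouinard's theorem and stratification for all spaces with Noetherian mod $p$ cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the category of module spectra over the mod $p$ cochains on a space $X$ is stratified and costratified whenever $H^*(X;\F_p)$ is Noetherian. This answers a question of Barthel, Castellana, Heard, and Valenzuela, who reduced the problem for $p$-good spaces to an analogue of Chouinard's theorem. We establish that analogue in a strong form: $H^*(X;\F_p)$ is Noetherian if and only if $C^*(X;\F_p)$ is finitely built from the cochains on the elementary abelian $p$-subgroups of $X$. The proof combines algebraic Smith theory with an induction on the rank of central subgroups.
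\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Background and motivation}

Let $R$ be a commutative ring spectrum with $\pi_*R$ Noetherian. When $\Mod_R$ is stratified in the sense of Benson, Iyengar, and Krause \cite{BIKa}, its localizing subcategories correspond to the subsets of $\Spec^h(\pi_*R)$. Costratification \cite{BIKc} is the parallel property for colocalizing subcategories. The basic stratified examples are discrete Noetherian rings \cite{Nee} and the cochains on the classifying space of a finite group \cite{BIKb}. The proof in the second case reduces to elementary abelian subgroups by Chouinard's theorem \cite{Cho}. Later work covered compact Lie groups \cite{BG}, spaces built from spherical fibrations \cite{Sha}, and many homotopical groups \cite{BCHV1}. Barthel, Castellana, Heard, and Valenzuela \cite{BCHV2} then posed the general problem.

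\begin{quest}
Suppose that $H^*(X;\F_p)$ is Noetherian. What more must be assumed about $X$ for $\Mod_{C^*(X;\F_p)}$ to be stratified?
\end{quest}

They proved stratification for Kac--Moody groups and for connected $H$-spaces with Noetherian cohomology. For a $p$-good connected space $X$, they showed that stratification is equivalent to \emph{Chouinard's condition} \cite[Theorem C]{BCHV2}. This asks that induction and coinduction be conservative along a map
\[
\rho_X\colon C^*(X;\F_p)\longrightarrow \prod_{(V,\varphi)\in\cE(X)}C^*(BV;\F_p)
\]
to the cochains on the elementary abelian subgroups of $X$. Barthel, Castellana, Heard, and Sanders \cite[Section 20]{BCHS} showed that the condition is also equivalent to costratification. Most recently, Castellana and G\'omez \cite{CG1,CG2} settled the remaining $p$-local compact groups and the locally finite Artinian groups. They also proved stratification, over any Noetherian ring, for groups with a finite classifying space for proper actions.

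Each of these verifications uses structure on $X$ beyond its cohomology, such as a unitary representation, a finite equivariant cell structure, or a fibration. We show that no such structure is needed.

\subsection*{Main results}

Our first theorem answers the question. It assumes neither Chouinard's condition nor that $X$ is $p$-good.

\begin{thma}[Theorem~\ref{thm:strat}]
Let $k$ be a field of characteristic $p$, and let $X$ be any space such that $H^*(X;k)$ is Noetherian. Then $\Mod_{C^*(X;k)}$ is stratified and costratified.
\end{thma}

In particular, the localizing, colocalizing, and thick subcategories are classified and the telescope conjecture holds; see Corollary~\ref{cor:class}.

Theorem A follows from a form of Chouinard's theorem that characterizes Noetherian cohomology. By a \emph{subgroup} of $X$ we mean an elementary abelian $p$-group $V$ with a map $\varphi$ from $BV$ to the pro-$p$ completion of $X$ that makes $H^*(BV;\F_p)$ a finitely generated $H^*(X;\F_p)$-module.

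\begin{thmb}[Theorem~\ref{thm:main}]
For any space $X$, the following are equivalent:
\begin{enumerate}
\item The ring $H^*(X;\F_p)$ is Noetherian.
\item $C^*(X;\F_p)$ lies in the thick subcategory of $\Mod_{C^*(X;\F_p)}$ generated by the modules $C^*(BV;\F_p)$, where $(V,\varphi)$ runs through the subgroups of $X$.
\end{enumerate}
In particular, every $p$-good connected space with Noetherian mod $p$ cohomology satisfies Chouinard's condition.
\end{thmb}

For finite groups, (2) goes back to Carlson \cite{Car}, and for compact Lie groups it is due to Benson and Greenlees \cite[Theorem 3.1]{BG}. Theorems A and B also hold for pro-$p$ spaces, so they apply to the continuous cochains of profinite groups. Finally, we allow more general coefficients.

\begin{thmc}[Theorem~\ref{thm:rings}]
Let $X$ be a space with finitely generated integral homology groups, and let $A$ be a commutative Noetherian ring such that $H^*(X;A)$ is Noetherian. If $A$ has nonzero characteristic, or if $H^*(X;\Q)$ is finite-dimensional, then $\Mod_{C^*(X;A)}$ is stratified and costratified.
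\end{thmc}

The last hypothesis is used only at primes of residue characteristic zero. We do not know whether it can be removed.

\subsection*{Outline of the methods}

Write $R=C^*(X;\F_p)$. The components of $\map(BV,X)$ play the role of centralizers. We prove Theorem B by descending induction on the rank of a central subgroup $C$ of $X$, in three steps.

First, algebraic Smith theory shows that the evaluation map $BV\times\map(BV,X)\to X$ is flat on cohomology at suitable primes over the open stratum of $V$. The underlying relation between Lannes' functor and completion is due to Dwyer and Wilkerson \cite{DW1}.

Second, we approximate $R$ by the cochains on centralizers of subgroups that do not factor through $C$. These centralizers have larger central subgroups, so the inductive hypothesis applies to them. Away from the closed stratum of $C$, flatness makes the errors in the approximation phantom, and two phantom maps compose to zero. It follows that a Koszul object $R\mm y$, whose support meets that stratum only at the origin, is finitely built from subgroups of $X$.

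Third, we translate $R\mm y$ by the action of $BC$. The result is a nonzero free $R$-module, and it is still finitely built from subgroups of $X$.

Approximation by centralizers is modelled on work of Dwyer--Wilkerson \cite{DW2} and Henn \cite{Hen}. Passing to centralizers with larger centre is the strategy of Kuhn \cite{Kuh} and Heard \cite{Hea} for bounding nilpotence degrees. The freeness in the third step is a variant of the Broto--Henn proof \cite{BH} of Duflot's theorem. Purity was brought to bear on Chouinard's condition, in a different way, in \cite{CG1}.

\subsection*{Organization of the paper}

Section~\ref{sec:lannes} recalls Lannes' theory and proves the flatness statement. Section~\ref{sec:modules} collects three lemmas on modules over cochain algebras. Theorem B is proved in Section~\ref{sec:chouinard}. Theorems A and C are deduced in Section~\ref{sec:strat}, which ends with examples.

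\subsection*{Notation and conventions}
\begin{itemize}
\item Unless indicated otherwise, $H^*$, $C^*$, and $\otimes$ are taken over $\F_p$, so $\pi_{-n}C^*(X)=H^n(X)$. The letters $C,U,V,W$ denote elementary abelian $p$-groups.
\item Graded rings are graded-commutative, and ideals, primes, elements, and localizations are homogeneous. A Noetherian such ring is finite over its central even part, so the Artin--Rees, Krull, and Nakayama lemmas apply as usual. A ring map is \emph{finite} if its target is a finitely generated module over its source.
\item We let $e_V\in H^*(BV)$ be the product of the Bocksteins of all nonzero classes in $H^1(BV)$.
\item For an $R$-module $M$ and elements $z_1,\dots,z_n\in\pi_*R$ of even degree, we write $M\mm z=M\otimes_RR/z_1\otimes_R\dots\otimes_RR/z_n$. Restriction of scalars is omitted from the notation.
\end{itemize}

\section{Lannes' theory and flatness}\label{sec:lannes}

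In this section we state the results from unstable homotopy theory that we use, and derive a local flatness property of evaluation maps.

\subsection{Pro-$p$ spaces}

A space is \emph{$p$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all of which are finite $p$-groups. A \emph{pro-$p$ space} is a pro-object $X=\{X_i\}$ in the $\infty$-category of $p$-finite spaces; see \cite{Mor} and \cite[Section 3]{Lur}. We set
\[
C^*(X)=\colim_i C^*(X_i),\qquad \map(BV,X)=\{\map(BV,X_i)\}.
\]
Every space $X$ has a pro-$p$ completion $\widehat X$, which has the same maps to $p$-finite spaces as $X$. Since $K(\F_p,n)$ is $p$-finite, $C^*(\widehat X)\simeq C^*(X)$ as commutative ring spectra. We may therefore work with pro-$p$ spaces, for which Lannes' theory has no convergence hypotheses.

Let $\mathcal U$ and $\mathcal K$ be the categories of unstable modules and unstable algebras over the Steenrod algebra. Lannes' functor $T_V$ is left adjoint to $H^*(BV)\otimes-$ on $\mathcal U$. It is exact and preserves tensor products \cite{Lan}.

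\begin{thm}[Lannes, Morel \cite{Lan,Mor}]\label{thm:lannes}
For every pro-$p$ space $X$, evaluation induces an isomorphism $T_VH^*(X)\cong H^*(\map(BV,X))$, and cohomology induces a bijection $[BV,X]\cong\Hom_{\mathcal K}(H^*(X),H^*(BV))$.
\end{thm}

If $H^*(X)$ is Noetherian, then the idempotents of $H^0(X)$ split $X$ into finitely many connected pro-$p$ spaces. Each has a base point, by the case $V=0$ of the theorem.

\subsection{Subgroups and centralizers}

For the rest of this section, $X$ is a connected pro-$p$ space and $K=H^*(X)$ is Noetherian, hence finitely generated. A subgroup of $X$ is a pair $(V,\varphi)$ with $\varphi\colon BV\to X$ and $\varphi^*\colon K\to H^*(BV)$ finite. A morphism $(V,\varphi)\to(U,\psi)$ is a homomorphism $j\colon V\to U$ with $\psi\circ Bj\simeq\varphi$. By Theorem~\ref{thm:lannes}, this is Rector's category of $K$. Let $\cE(X)$ be a set of representatives for its isomorphism classes.

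\begin{thm}[Rector, Broto--Zarati, Dwyer--Wilkerson]\label{thm:rector}
\leavevmode
\begin{enumerate}
\item The set $\cE(X)$ is finite.
\item Every map $BW\to X$ is homotopic to $\varphi\circ Bq$ for a surjection $q\colon W\to V$ and some $(V,\varphi)\in\cE(X)$.
\item Let $\Omega$ be an algebraically closed field of characteristic $p$. Every ring map $K\to\Omega$ has the form $v\circ\varphi^*$, with $(V,\varphi)\in\cE(X)$ and $v\colon H^*(BV)\to\Omega$ a ring map such that $v(e_V)\neq0$. If it also has the form $u\circ\psi^*$ for a subgroup $(U,\psi)$, then $u=v\circ Bj^*$ for some morphism $j\colon(V,\varphi)\to(U,\psi)$.
\end{enumerate}
\end{thm}

Parts (1) and (3) are Rector's version \cite[Proposition 2.3 and Theorem 1.7]{Rec} of Quillen stratification \cite{Qui}; see \cite{BZ} for odd primes. Part (2) is \cite[Proposition 4.8]{DW2}.

\begin{cor}\label{cor:origin}
Let $k$ be a field of characteristic $p$ and $\fp$ a prime of $K\otimes k$. There are $(V,\varphi)\in\cE(X)$ and a prime $\fq$ of $H^*(BV;k)$ over $\fp$, with $e_V\notin\fq$, having the following property. For every subgroup $(U,\psi)$, each prime of $H^*(BU;k)$ over $\fp$ is the preimage of $\fq$ under some morphism $(V,\varphi)\to(U,\psi)$.
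\end{cor}
\begin{proof}
Apply (3) to an algebraic closure $\Omega$ of the fraction field of $(K\otimes k)/\fp$. Let $\fq$ be the kernel of the $k$-linear extension of $v$. It lies over $\fp$, and is homogeneous because $\varphi^*$ is finite. Since $\psi^*$ is finite, each prime of $H^*(BU;k)$ over $\fp$ is the kernel of a map to $\Omega$ extending $K\otimes k\to\Omega$.
\end{proof}

We say that $\fp$ \emph{originates} in $(V,\varphi)$.

The pro-$p$ space $\map(BV,X)$ has finitely many components, indexed by $[BV,X]$. Write $X^\varphi$ for the component of $\varphi$. For a map $Y\to X$, let $Y^\varphi$ be the preimage of $X^\varphi$ in $\map(BV,Y)$. For an unstable $K$-module $M$, let $T_\varphi M$ be the summand of $T_VM$ cut out by the corresponding idempotent of $T_VK$. Thus $H^*(Y^\varphi)=T_\varphi H^*(Y)$. Evaluation at the base point of $BV$ gives a map $Y^\varphi\to Y$, and makes $T_\varphi M$ a $K$-module.

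\begin{thm}[{Henn \cite[Corollary 1.12]{Hen}}]\label{thm:henn}
If $(V,\varphi)$ is a subgroup of $X$ and the unstable $K$-module $M$ is finitely generated over $K$, then so is $T_\varphi M$.
\end{thm}

\subsection{Local flatness}

Put $H=H^*(BV)$. Let $\Fix$ be the left adjoint of the functor $H\otimes-$ from $\mathcal U$ to unstable $H$-modules. We need the following facts from \cite[Section 4.6]{Lan} and \cite{DW1,LZ}.

\begin{thm}[Lannes, Dwyer--Wilkerson, Lannes--Zarati]\label{thm:smith}
The functor $\Fix$ is exact, and $\Fix(N\otimes_HN')\cong\Fix N\otimes\Fix N'$. If $N$ is finitely generated over $H$, then the unit $N\to H\otimes\Fix N$ becomes an isomorphism after inverting $e_V$.
\end{thm}

Fix a subgroup $(V,\varphi)$ of $X$. We regard $B=H\otimes T_\varphi K$ as a $K$-algebra through the evaluation map $BV\times X^\varphi\to X$. The augmentation of $T_\varphi K$ gives a map $\epsilon\colon B\to H$ whose restriction to $K$ is $\varphi^*$.

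\begin{prop}\label{prop:flat}
Let $\fq\subset B$ be the preimage under $\epsilon$ of a prime of $H$ not containing $e_V$.
\begin{enumerate}
\item $B_\fq$ is flat over $K$.
\item For every unstable $K$-module $M$ that is finitely generated over $K$, the natural map $B_\fq\otimes_KM\to(H\otimes T_\varphi M)_\fq$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
Let $A=H\otimes K$, let $I$ be the kernel of $(1,\varphi^*)\colon A\to H$, and let $J=\ker\epsilon$. The $H$-algebra map $A\to B$ extending $K\to B$ takes $I$ into $J$. Put $M'=H\otimes M$ and $M''=H\otimes T_\varphi M$.

By adjunction, $\Fix M'=T_VM$, and $\Fix$ takes $A\to H$ to the map $T_VK\to\F_p$ adjoint to $\varphi^*$. The kernel $\fn$ of the latter map is therefore $\Fix I$. The submodule $I^nM'$ is the image of $I\otimes_H\dots\otimes_HI\otimes_HM'\to M'$. Hence Theorem~\ref{thm:smith} gives, for $n\geq1$,
\[
\Fix(M'/I^nM')\cong T_VM/\fn^nT_VM= T_\varphi M/\fn^nT_\varphi M.
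\]
The last equality holds because $\fn$ contains the idempotents of all other components. As $M'/I^nM'$ is finitely generated over $H$, the same theorem shows that $M'\to M''$ induces an isomorphism
\begin{equation}\label{eq:completion}
(M'/I^nM')[e_V^{-1}]\cong(M''/J^nM'')[e_V^{-1}].
\end{equation}

From now on we invert $e_V$ everywhere without changing notation. The rings $A$ and $B$ are Noetherian by Theorem~\ref{thm:henn}. Taking $M=K$ in \eqref{eq:completion} gives $A/I^n\cong B/J^n$. Thus, for every $A$-module $N$,
\begin{equation}\label{eq:modJ}
(B\otimes_AN)/J^n(B\otimes_AN)\cong N/I^nN.
\end{equation}

Let $N\subseteq N'$ be finitely generated $A$-modules, and let $z$ lie in the kernel of $B\otimes_AN\to B\otimes_AN'$. By the Artin--Rees lemma there is a $d$ with $N\cap I^{n+d}N'\subseteq I^nN$ for all $n$. By \eqref{eq:modJ}, the image of $z$ in $N/I^{n+d}N$ vanishes in $N'/I^{n+d}N'$, so it vanishes in $N/I^nN$. Hence $z\in\bigcap_nJ^n(B\otimes_AN)$. Since $J\subseteq\fq$, Krull's theorem shows that $z$ vanishes at $\fq$. So $B_\fq$ is flat over $A$, which is flat over $K$. This proves (1).

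The map $B\otimes_KM=B\otimes_AM'\to M''$ is a map of finitely generated $B$-modules. By \eqref{eq:completion} and \eqref{eq:modJ}, it is an isomorphism modulo every power of $J$. Its cokernel vanishes at $\fq$ by Nakayama's lemma, and its kernel by Krull's theorem. This proves (2).
\end{proof}

\section{Modules over cochain algebras}\label{sec:modules}

This section contains the facts about module spectra that enter the induction. The first two are known, and we include their short proofs.

\subsection{Truncations and phantom maps}

The following lemma is part of the weight structure of Keller and Nicol\'as \cite{KN}.

\begin{lem}\label{lem:trunc}
Let $k$ be a field and $R$ an augmented commutative $k$-algebra spectrum with $\pi_0R=k$ and $\pi_iR=0$ for $i>0$.
\begin{enumerate}
\item For every $R$-module $N$ and $m\in\Z$, there is a map $N_{\le m}\to N$ that identifies $\pi_*N_{\le m}$ with $\bigoplus_{i\le m}\pi_iN$. If $\pi_iM=0$ for $i>m$, then every map $M\to N$ factors through $N_{\le m}$.
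\item If $\pi_*N$ is finite-dimensional over $k$, then $N\in\Thick_R(k)$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $N^0=N$. Let $N^{j+1}$ be the cofibre of $P_j\to N^j$, where $P_j$ is free on a $k$-basis of $\bigoplus_{i\le m}\pi_iN^j$. We have $\pi_iP_j=0$ for $i>m$, and $\pi_iP_j\to\pi_iN^j$ is bijective for $i=m$ and surjective for $i<m$. Therefore $\pi_iN^j\to\pi_iN^{j+1}$ is bijective for $i>m$ and zero for $i\le m$. Let $N_{\le m}$ be the fibre of $N\to N_{>m}=\colim_jN^j$. It has the stated homotopy groups.

The module $N_{\le m}$ has an exhaustive filtration with quotients $P_j$. If $\pi_iN'=0$ for $i\le m$, then $\Hom_R(P_j,N')$ has homotopy only in positive degrees, and the Milnor sequence gives $[N_{\le m},N']=0$. A module $M$ as in (1) is equivalent to $M_{\le m}$, so $[M,N_{>m}]=0$. This proves (1).

For (2), truncation reduces us to the case that $\pi_*N$ is concentrated in degree $0$. The fibre of $R\to k$ has homotopy in negative degrees, so every map from it to $N$ is null. Thus each map $R\to N$ factors through $k$, and a basis of $\pi_0N$ gives an equivalence $\bigoplus k\simeq N$.
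\end{proof}

A map $M\to N$ is \emph{phantom} if its composite with every map from a compact module to $M$ is null. For the next lemma, compare \cite{CS}.

\begin{lem}\label{lem:phantom}
If $\pi_*R$ and $\pi_*M$ are countable, then any composite $M\to M'\to M''$ of two phantom maps of $R$-modules is null.
\end{lem}
\begin{proof}
The module $M$ can be built from countably many cells, so it is the colimit of a sequence of compact modules $P_i$. There is a cofibre sequence $\bigoplus P_i\to M\to\Sigma\bigoplus P_i$. The first phantom map vanishes on $\bigoplus P_i$, so it factors through a map $\Sigma\bigoplus P_i\to M'$. The second phantom map annihilates every such map.
\end{proof}

\subsection{Koszul objects}

Systems of parameters will always consist of elements of positive even degree.

\begin{lem}\label{lem:free}
Let $Y$ be a connected pro-$p$ space with $L=H^*(Y)$ Noetherian. Put $S=C^*(Y)$, $S'=C^*(BW)\otimes S$, and $L'=\pi_*S'$.
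\begin{enumerate}
\item Suppose that $z_1,\dots,z_w\in L'$ reduce modulo $L^{>0}$ to a system of parameters of $H^*(BW)$. Then $S'\mm z$ is a nonzero finite free $S$-module, with homotopy $L'/(z)$.
\item If $Q$ is a compact $S'$-module and $\pi_*Q$ is finitely generated over $L$, then $Q$ is a compact $S$-module.
\end{enumerate}
\end{lem}
\begin{proof}
Since $H^*(BW)$ is Cohen--Macaulay, it is free on finitely many elements $b_j$ over the polynomial ring on the reductions of the $z_i$. The products $z^\alpha b_j$ therefore reduce to a basis of $L'/L^{>0}L'$. As $L'$ is free over $L$, they form an $L$-basis of $L'$. So $z$ is a regular sequence and $L'/(z)$ is $L$-free on the $b_j$. This proves (1).

For (2), let $\fa$ be the kernel of $L'\to\pi_*\End_{S'}(Q)$. As $Q$ is compact, $\End_{S'}(Q)\in\Thick_{S'}(Q)$, so $L'/\fa$ is finite over $L$. The image of $\fa$ in $H^*(BW)$ thus has finite codimension, and we can choose $z_1,\dots,z_w\in\fa$ as in (1). These elements act trivially on $Q$, so $Q$ is a retract of $Q\mm z$. The latter lies in $\Thick_{S'}(S'\mm z)$, and is therefore compact over $S$ by (1).
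\end{proof}

\section{Chouinard's theorem}\label{sec:chouinard}

In this section we prove Theorem B. For a pro-$p$ space $X$, let $\cT(X)$ be the thick subcategory of $\Mod_{C^*(X)}$ generated by the modules $C^*(BV)$, for the subgroups $(V,\varphi)$ of $X$. Until Theorem~\ref{thm:main}, we assume that $X$ is connected and that $K=H^*(X)$ is Noetherian. We write $R=C^*(X)$ and $\fm=K^{>0}$.

\subsection{Central subgroups}

\begin{defn}
A \emph{central subgroup} of $X$ is a group $C$ with a map $a\colon BC\times X\to X$ such that the restriction of $a$ to $X$ is homotopic to the identity, and the restriction $\sigma\colon BC\to X$ of $a$ is a subgroup of $X$. A map $\chi\colon BU\to X$ \emph{factors through $C$} if $\chi\simeq\sigma\circ B\pi$ for some homomorphism $\pi\colon U\to C$.
\end{defn}

No associativity is required of $a$. The trivial group is always central. Since $\sigma^*$ is finite, $\rank C$ is at most the Krull dimension $\dim K$. We fix a central subgroup $(C,a)$ of rank $c$.

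\begin{lem}\label{lem:centre}
If $\chi\colon BU\to X$ does not factor through $C$, then $X^\chi$ has a central subgroup of rank $c+1$.
\end{lem}
\begin{proof}
Letting $BC$ act on the target through $a$, and $BU$ on the source by translation, gives a map
\[
\tilde a\colon B(C\times U)\times X^\chi\longrightarrow X^\chi
\]
that restricts to the identity of $X^\chi$. Its restriction to $B(C\times U)$, followed by $X^\chi\to X$, is $a\circ(1\times\chi)$. By Theorem~\ref{thm:rector}(2), this composite is homotopic to $\varphi\circ Bq$ for a surjection $q\colon C\times U\to V$ and a subgroup $(V,\varphi)$.

The restriction $q|_C$ is injective because $\sigma^*$ is finite. It is not surjective, since otherwise $\chi$ would factor through $C$. Hence there is a subgroup $U_0\le U$ of order $p$ such that $q$ is injective on $C\times U_0$. Then $H^*(B(C\times U_0))$ is finite over $K$, and so over $H^*(X^\chi)$. Restricting $\tilde a$ to $C\times U_0$ gives the required central subgroup.
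\end{proof}

The next proposition uses the action of $BC$ to recover $R$ from a Koszul object.

\begin{prop}\label{prop:sweep}
There are elements $y_1,\dots,y_c\in K$ of positive even degree such that:
\begin{enumerate}
\item $K/(\ker\sigma^*,y_1,\dots,y_c)$ is finite-dimensional.
\item If $R\mm y\in\Thick_R\bigl(C^*(BU)\mm y\mid(U,\psi)\in\cE(X)\bigr)$, then $R\in\cT(X)$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $R'=C^*(BC)\otimes R$ and $K'=\pi_*R'$. Let $s\colon R'\to R'$ be induced by the self-map $(\mathrm{pr}_1,a)$ of $BC\times X$, so that $s(1\otimes x)=a^*(x)$. On homotopy, $s$ is $H^*(BC)$-linear and is the identity modulo $H^{>0}(BC)$. Hence $s$ is an equivalence.

Define $\tau\colon K\to H^*(BC)$ by reducing $s^{-1}(1\otimes x)$ modulo $1\otimes\fm$. Applying $s$ gives the middle isomorphism in
\[
H^*(BC)/(\tau\fm)=K'/\bigl(1\otimes\fm,\,s^{-1}(1\otimes\fm)\bigr)\cong K'/\bigl(a^*\fm,\,1\otimes\fm\bigr)=H^*(BC)/(\sigma^*\fm).
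\]
So $\tau$ is finite, and $K/(\ker\sigma^*\cap\ker\tau)$ has Krull dimension $c$. Choose $y_1,\dots,y_c$ to represent a system of parameters of this ring. Then (1) holds, and $\tau(y)$ is a system of parameters of $H^*(BC)$.

Consider the exact functor $\Psi\colon\Mod_R\to\Mod_R$ that sends $M$ to the $R'$-module $C^*(BC)\otimes M$, restricted along $a^*\colon R\to R'$. The equivalence $s$ identifies $\Psi(R\mm y)$ with $R'\mm s^{-1}(1\otimes y)$, where $R$ now acts through the second factor. By Lemma~\ref{lem:free}(1), $\Psi(R\mm y)$ is a nonzero finite free $R$-module, and $K'/(1\otimes y)$ is finite over $K$ via $a^*$. To prove (2), it therefore suffices to show that $\Psi(C^*(BU)\mm y)\in\cT(X)$ for each $(U,\psi)\in\cE(X)$.

This module is the restriction of
\[
Q=C^*(B(C\times U))\mm(1\otimes\psi^*y)
\]
along $a\circ(1\times\psi)$. Since $\psi^*$ is finite, $\pi_*Q$ is finitely generated over $K'$. It is annihilated by a power of the ideal $(1\otimes y)$, so it is finitely generated over $K$ via $a^*$. By Theorem~\ref{thm:rector}(2), we may write $C\times U\cong W\times V$ in such a way that $a\circ(1\times\psi)$ is the projection to $BV$ followed by a subgroup $\varphi\colon BV\to X$. Then $\pi_*Q$ is finitely generated over $H^*(BV)$. By Lemma~\ref{lem:free}(2), $Q$ is a compact $C^*(BV)$-module, so its restriction along $\varphi$ lies in $\cT(X)$.
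\end{proof}

\subsection{Approximation by centralizers}

Let $\Phi\subseteq\cE(X)$ consist of the subgroups that do not factor through $C$. For a pro-$p$ space $Y$ over $X$, put
\[
\Theta Y=\coprod_{(V,\varphi)\in\Phi}Y^\varphi.
\]
Evaluation at base points gives a natural map $\Theta Y\to Y$. Thus $\Theta$ is an endofunctor of pro-$p$ spaces over $X$, with a natural transformation to the identity. By Theorem~\ref{thm:henn}, each $H^*(\Theta^jX)$ is finite over $K$.

\begin{prop}\label{prop:approx}
Let $y_1,\dots,y_c$ be as in Proposition~\ref{prop:sweep}. Then $R\mm y$ lies in the thick subcategory of $\Mod_R$ generated by $\F_p$ and the modules $C^*(\Theta^jX)\mm y$ with $j\geq1$.
\end{prop}
\begin{proof}
Define $n$-cubes $Q_n$ of pro-$p$ spaces over $X$ by letting $Q_0=X$ and letting $Q_{n+1}$ be the map of $n$-cubes $\Theta Q_n\to Q_n$. Let $F_n$ and $F_n'$ be the total fibres of $C^*(Q_n)$ and $C^*(\Theta Q_n)$. Then $F_0=R$, and there are fibre sequences
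\[
F_{n+1}\longrightarrow F_n\longrightarrow F_n'.
\]
Each $\pi_*F_n$ is finitely generated over $K$. Every vertex of $\Theta Q_n$ has the form $\Theta^jX$ with $j\geq1$. Hence the cofibre of $F_n\to R$ lies in $\Thick_R(C^*(\Theta^jX)\mid j\geq1)$.

\smallskip
\emph{Step 1. If $x\in\ker\sigma^*$ has even degree, then $F_{n+1}[x^{-1}]\to F_n[x^{-1}]$ is phantom.}

Let $P$ be a compact $R$-module, and let $z\in\pi_*\Hom_R(P,F_n)$ come from $\pi_*\Hom_R(P,F_{n+1})$. We must show that a power of $x$ annihilates $z$. Equivalently, $\Ann(z)\not\subseteq\fp$ for every prime $\fp$ of $K$ with $x\notin\fp$.

Such a prime originates in some $(V,\varphi)\in\cE(X)$. We have $\varphi^*(x)\neq0$, so $(V,\varphi)\in\Phi$. Put $E=C^*(BV\times X^\varphi)$, an $R$-algebra through evaluation, and $B=\pi_*E$. By Corollary~\ref{cor:origin}, there is a prime $\fq$ of $B$ over $\fp$ to which Proposition~\ref{prop:flat} applies. By that proposition and the K\"unneth spectral sequence, the natural map
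\[
E_\fq\otimes_RC^*(Y)\longrightarrow C^*(BV\times Y^\varphi)_\fq
\]
is an equivalence for every vertex $Y$ of $Q_n$.

The evaluation map factors as $BV\times Y^\varphi\to Y^\varphi\to Y$, naturally in $Y$, where the first map is the translation action of $BV$. So the unit $C^*(Y)\to E_\fq\otimes_RC^*(Y)$ factors naturally through $C^*(\Theta Y)$. Passing to total fibres, the unit $F_n\to E_\fq\otimes_RF_n$ factors through $F_n'$, and so vanishes on $F_{n+1}$. Therefore $1\otimes z=0$ in
\[
\pi_*\Hom_R(P,E_\fq\otimes_RF_n)\cong B_\fq\otimes_K\pi_*\Hom_R(P,F_n).
\]
By flatness, this forces $B_\fq/\Ann(z)B_\fq=0$. Since $\fq$ lies over $\fp$, we get $\Ann(z)\not\subseteq\fp$.

\smallskip
\emph{Step 2. Passage to local cohomology.}

Choose elements $x_1,\dots,x_r\in\ker\sigma^*$ of positive even degree that generate this ideal up to radical. Let $\Gamma_i$ be the fibre of $R\to R[x_i^{-1}]$. By Step 1, both maps in
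\[
F_{n+2}\longrightarrow F_{n+1}[x_i^{-1}]\longrightarrow F_n[x_i^{-1}]
\]
are phantom. Their composite is null by Lemma~\ref{lem:phantom}, so $F_{n+2}\to F_n$ lifts to $\Gamma_i\otimes_RF_n$. Using one such lift for each $i$, we find that $F_{2r}\to R$ lifts to $\Gamma_1\otimes_R\dots\otimes_R\Gamma_r$. Consequently, the map $g\colon F_{2r}\mm y\to R\mm y$ factors through
\[
G=\Gamma_1\otimes_R\dots\otimes_R\Gamma_r\otimes_RR\mm y.
\]

\smallskip
\emph{Step 3. The map $g$ factors through an object of $\Thick_R(\F_p)$.}

Each $y_i$ acts nilpotently on $R\mm y$. So $G$ is also obtained by tensoring $R\mm y$ with the stable Koszul complex on the whole sequence $(x,y)$. The Koszul filtration gives a spectral sequence with finitely many lines, from the local cohomology $H^*_{(x,y)}(\pi_*(R\mm y))$ to $\pi_*G$.

By Proposition~\ref{prop:sweep}(1), $\pi_*(R\mm y)$ is finitely generated over the polynomial ring $\F_p[x,y]$. Its local cohomology modules are therefore Artinian. In particular, they are finite-dimensional in each degree and vanish in large cohomological degrees. Thus each $\pi_iG$ is finite-dimensional, and $\pi_iG=0$ for $i\ll0$.

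On the other hand, there is an $m$ with $\pi_i(F_{2r}\mm y)=0$ for $i>m$. By Lemma~\ref{lem:trunc}, $g$ factors through $G_{\le m}$, and $G_{\le m}\in\Thick_R(\F_p)$.

\smallskip
Now pass to the Verdier quotient by the thick subcategory in the statement. There $g$ is invertible, because its cofibre lies in that subcategory, and $g$ is zero by Step 3. So $R\mm y$ vanishes in the quotient.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $X$ be a space or a pro-$p$ space. Then $H^*(X)$ is Noetherian if and only if $C^*(X)\in\cT(X)$.
\end{thm}
\begin{proof}
After completion, $X$ is a pro-$p$ space. Suppose that $H^*(X)$ is Noetherian. It suffices to treat each component, so we may assume that $X$ is connected. We prove $C^*(X)\in\cT(X)$ for all pairs consisting of such an $X$ and a central subgroup $C$, by induction on the non-negative integer
\[
\delta(X,C)=\dim H^*(X)-\rank C.
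\]
This suffices, since $C$ may be taken to be trivial.

Let $Z$ be one of the finitely many components of $\Theta^jX$, with $j\geq1$. By the exponential law, $Z=X^\chi$ for a map $\chi\colon B(V_1\times\dots\times V_j)\to X$ whose restriction to $BV_1$ belongs to $\Phi$. In particular, $\chi$ does not factor through $C$. By Lemma~\ref{lem:centre}, $Z$ has a central subgroup $C'$ with $\rank C'=\rank C+1$. Moreover, $H^*(Z)$ is finite over $H^*(X)$, so it is Noetherian of dimension at most $\dim H^*(X)$. Hence $0\le\delta(Z,C')<\delta(X,C)$. In particular, no such $Z$ exists when $\delta(X,C)=0$.

By induction, $C^*(Z)\in\cT(Z)$. Every subgroup of $Z$ gives a subgroup of $X$, again because $H^*(Z)$ is finite over $H^*(X)$. So $C^*(\Theta^jX)\in\cT(X)$ for all $j\geq1$. Also, $\F_p$ is a retract of $\F_p\mm y$, which is the module $C^*(BU)\mm y$ for the trivial subgroup $U$. Proposition~\ref{prop:approx} now verifies the hypothesis of Proposition~\ref{prop:sweep}(2), and we conclude that $C^*(X)\in\cT(X)$.

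Conversely, suppose that $C^*(X)\in\cT(X)$. Then $C^*(X)$ is built from finitely many of the generators $C^*(BV_i)$. Each $H^*(BV_i)$ is a finitely generated algebra that is integral over $H^*(X)$. So all of them are finite over a single finitely generated subalgebra $K_0\subseteq H^*(X)$. The modules whose homotopy is finitely generated over $K_0$ form a thick subcategory. Therefore $H^*(X)$ is finite over $K_0$, and hence Noetherian.
\end{proof}

\begin{cor}
Every $p$-good connected space $X$ with Noetherian mod $p$ cohomology satisfies Chouinard's condition.
\end{cor}
\begin{proof}
The map $\rho_X\colon R\to S$ of \cite{BCHV2} is induced by maps $BV\to X^\wedge_p$ to the Bousfield--Kan completion, one for each isomorphism class in Rector's category. Theorem~\ref{thm:main}, applied to $X^\wedge_p$, gives $R\in\Thick_R(S)$. So if $S\otimes_RM\simeq0$ or $\Hom_R(S,M)\simeq0$, then $M\simeq0$.
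\end{proof}

\section{Stratification and costratification}\label{sec:strat}

In this section we deduce Theorems A and C. The descent argument is that of \cite{BIKb,BCHV2,BCHS}. We give it one prime at a time, in a form that applies to pro-$p$ spaces and to general coefficients.

\subsection{Descent at a prime}

Let $R$ be a Noetherian commutative ring spectrum. For a prime $\fp$ of $\pi_*R$ there is a nonzero idempotent module $\Gamma_\fp R$, and
\[
\Gamma_\fp M=\Gamma_\fp R\otimes_RM,\qquad\Lambda^\fp M=\Hom_R(\Gamma_\fp R,M).
\]
The support of $M$ is the set of $\fp$ with $\Gamma_\fp M\not\simeq0$. The category $\Mod_R$ is \emph{stratified} if every $\Gamma_\fp\Mod_R$ is a minimal localizing subcategory. It is \emph{costratified} if every $\Lambda^\fp\Mod_R$ is a minimal colocalizing subcategory.

We use two standard facts, recalled in \cite[Section 1]{BCHV2}. First, every module $M$ lies in the localizing subcategory generated by the $\Gamma_\fp M$. Second, for a map $R\to S$ of Noetherian commutative ring spectra, the $R$-support of an $S$-module is the image of its $S$-support. Together they give
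\begin{equation}\label{eq:fibre}
\Gamma_\fp R\otimes_RS\in\Loc_S(\Gamma_\fr S\mid\fr\text{ lies over }\fp).
\end{equation}

\begin{lem}\label{lem:descent}
Let $R\to S$ be a map of Noetherian commutative ring spectra, with $\Mod_S$ stratified and costratified. Let $\fq$ be a prime of $\pi_*S$ over $\fp$, and suppose that $\Gamma_\fp R\in\Loc_R(\Gamma_\fq S)$. Then $\Gamma_\fp\Mod_R$ and $\Lambda^\fp\Mod_R$ are minimal.
\end{lem}
\begin{proof}
Put $G=\Gamma_\fq S$. If $M\in\Gamma_\fp\Mod_R$ is nonzero, then $M\in\Loc_R(G\otimes_RM)$. So $G\otimes_RM$ is a nonzero object of $\Gamma_\fq\Mod_S$, and it generates $G$ by minimality. Hence
\[
\Gamma_\fp R\in\Loc_R(G)\subseteq\Loc_R(G\otimes_RM)\subseteq\Loc_R(M),
\]
and $M$ generates $\Gamma_\fp\Mod_R$.

Dually, every $N\in\Lambda^\fp\Mod_R$ lies in $\Coloc_R(\Hom_R(G,N))$, and $\Hom_R(G,N)$ is an object of $\Lambda^\fq\Mod_S$. If $N$ is nonzero, then so is this object. For any $N'\in\Lambda^\fp\Mod_R$, minimality then gives
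\[
N'\in\Coloc_R(\Hom_R(G,N'))\subseteq\Coloc_R(\Hom_R(G,N))\subseteq\Coloc_R(N).\qedhere
\]
\end{proof}

\subsection{Coefficients in a field}

Let $k$ be a field of characteristic $p$. The category $\Mod_{C^*(BV;k)}$ is stratified and costratified, by \cite{BIKb,BIKc} and its identification with the homotopy category of injective $kV$-modules \cite{BK}. For a pro-$p$ space $X$, we set $C^*(X;k)=C^*(X)\otimes k$.

\begin{thm}\label{thm:strat}
Let $X$ be a space or a pro-$p$ space such that $H^*(X;k)$ is Noetherian. Then $\Mod_{C^*(X;k)}$ is stratified and costratified.
\end{thm}
\begin{proof}
The hypothesis forces $H^*(X;k)$ to be finite-dimensional in each degree. So $C^*(X;k)\simeq C^*(X)\otimes k$ for a space as well, and $H^*(X)$ is Noetherian. Treating each component separately, we may assume that $X$ is a connected pro-$p$ space. Put $R=C^*(X;k)$.

Given a prime $\fp$, choose $(V,\varphi)$ and $\fq$ as in Corollary~\ref{cor:origin}, and let $G=\Gamma_\fq C^*(BV;k)$. Theorem~\ref{thm:main}, base-changed to $k$, and \eqref{eq:fibre} show that
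\[
\Gamma_\fp R\in\Loc_R\bigl(\Gamma_\fr C^*(BU;k)\mid(U,\psi)\in\cE(X),\ \fr\text{ lies over }\fp\bigr).
\]
For each such $(U,\psi)$ and $\fr$, Corollary~\ref{cor:origin} provides a map of $R$-algebras $C^*(BU;k)\to C^*(BV;k)$ under which $\fq$ lies over $\fr$. As a $C^*(BU;k)$-module, $G$ then has support $\{\fr\}$. It therefore generates $\Gamma_\fr C^*(BU;k)$, by stratification for $U$. Hence $\Gamma_\fp R\in\Loc_R(G)$, and Lemma~\ref{lem:descent} applies.
\end{proof}

The general theory of \cite[Sections 4 and 6]{BIKa} and \cite[Section 9]{BIKc} now gives the following.

\begin{cor}\label{cor:class}
For $X$ as in Theorem~\ref{thm:strat}, the localizing and the colocalizing subcategories of $\Mod_{C^*(X;k)}$ are each in bijection with the subsets of $\Spec^hH^*(X;k)$. The thick subcategories of compact modules correspond to the specialization closed subsets, and every smashing localizing subcategory is generated by compact modules.
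\end{cor}

\subsection{Coefficients in a Noetherian ring}

\begin{thm}\label{thm:rings}
Let $X$ be a space with finitely generated integral homology groups, and let $A$ be a commutative Noetherian ring such that $H^*(X;A)$ is Noetherian. Assume that $A$ has nonzero characteristic or that $H^*(X;\Q)$ is finite-dimensional. Then $\Mod_{C^*(X;A)}$ is stratified and costratified.
\end{thm}
\begin{proof}
We may assume that $X$ is connected. The finiteness of its homology gives $R:=C^*(X;A)\simeq C^*(X;\Z)\otimes_\Z A$, where the tensor product is derived. Let $\fp$ be a prime of $\pi_*R$, lying over $\fa\subset A$, and let $\kappa$ be the residue field of $\fa$. Put $S=R\otimes_A\kappa\simeq C^*(X;\kappa)$. We have $\Gamma_\fp R\simeq\Gamma_\fp R\otimes_A\Gamma_\fa A$, and $\Gamma_\fa A\in\Loc_A(\kappa)$ by \cite{Nee}. Therefore
\begin{equation}\label{eq:residue}
\Gamma_\fp R\in\Loc_R(\Gamma_\fp R\otimes_RS).
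\end{equation}

If $\kappa$ has characteristic zero, then $\pi_*S$ is finite-dimensional by assumption. Lemma~\ref{lem:trunc}(2) gives $S\in\Thick_S(\kappa)$, so \eqref{eq:residue} holds with $\kappa$ in place of $S$. By \eqref{eq:fibre}, Lemma~\ref{lem:descent} applies to $R\to\kappa$.

Suppose that $\kappa$ has characteristic $p$. It suffices to show that $\pi_*S$ is Noetherian and has at most one prime over $\fp$. Indeed, Lemma~\ref{lem:descent} then applies to $R\to S$, by Theorem~\ref{thm:strat}, \eqref{eq:fibre}, and \eqref{eq:residue}.

The cofibre $R/p\simeq C^*(X)\otimes(\F_p\otimes_\Z A)$ has finitely generated homotopy over $\pi_*R$. Its homotopy surjects onto $H^*(X)\otimes A/\fa$. So the latter ring is finite over $\pi_*R$, and its localization $\pi_*S=H^*(X)\otimes\kappa$ is Noetherian.

Next, let $z\in H^*(X)$ have even degree. The Bockstein of $\Z/p^{n+1}\to\Z/p^n$ is a derivation with values in an $\F_p$-vector space, so it vanishes on $p$th powers of even classes. By induction, $z^{p^n}$ lifts to $H^*(X;\Z/p^{n+1})$. The integral Bockstein of $z^{p^n}$ is therefore $p^n$ times a $p$-power torsion class. Since $\pi_*R$ is Noetherian, its $p$-power torsion has bounded exponent. So for large $n$ this Bockstein maps to zero in $\pi_*R$, and the image of $z^{p^n}$ in $\pi_*(R/p)$ comes from $\pi_*R$.

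It follows that every homogeneous element of $\pi_*S$, after multiplication by a unit of $\kappa$, has a power in the image of $\pi_*R$. Hence a prime of $\pi_*S$ is determined by its preimage in $\pi_*R$.
\end{proof}

\subsection{Examples}

\begin{ex}
Theorem~\ref{thm:strat} applies to every discrete group with finitely generated mod $p$ cohomology, with no assumption on its classifying space for proper actions. The subgroups in Theorem~\ref{thm:main} are then those of the pro-$p$ completion of $BG$, and need not come from subgroups of $G$.
\end{ex}

\begin{ex}
Let $G$ be a profinite group whose continuous mod $p$ cohomology is finitely generated. The limit of the completions $\widehat{B(G/N)}$, over the open normal subgroups $N$, is a pro-$p$ space whose cochains are the continuous cochains of $G$. The modules over these cochains are thus stratified and costratified.
\end{ex}

\begin{ex}
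Let $G$ have a finite classifying space for proper actions, and let $A$ be a commutative Noetherian ring. Then $BG$ has finitely generated homology groups and finite-dimensional rational cohomology. Castellana and G\'omez \cite{CG2} prove that $H^*(G;A)$ is Noetherian and that $\Mod_{C^*(BG;A)}$ is stratified. Given the first of these statements, Theorem~\ref{thm:rings} recovers the second and also gives costratification.
\end{ex}

\end{document}
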